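\documentclass[12pt,a4paper]{article}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\E{\mathbb E}
\def\eps{\varepsilon}
\def\mm{\mathfrak m}
\def\cI{\mathcal I}
\def\bL{\overline\Lambda}
\def\lr{\leftrightarrow}

\title{Finite and infinite cycles in Gibbs measures\\ on permutations of $\Z^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent Give a permutation $\sigma$ of $\Z^d$ the formal weight $\exp\{-\alpha\sum_xV(\sigma(x)-x)\}$. Armend\'ariz, Ferrari, Groisman and Leonardi proved that, for $\alpha$ above a threshold $\alpha^*(V)$, the specifications with identity boundary conditions converge to an ergodic Gibbs measure, and that no other Gibbs measure has only finite cycles. For the Gaussian potential we determine the dimensions in which the threshold can be removed. If $d\le2$, their theorem holds for every $\alpha>0$. If $d\ge3$, it fails for small $\alpha$: large cubes contain macroscopic cycles, and every Gibbs measure has infinite cycles almost surely. Both results extend to wider classes of potentials. We also show that, for $d\ge2$ and every finite, even, strictly convex potential, the theorem remains true strictly below $\alpha^*(V)$.
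\end{abstract}

\section{Introduction}

In Feynman's picture of the Bose gas \cite{F}, condensation appears as the formation of long cycles in a random permutation of the particles. In the lattice version of this picture one fixes a potential $V$ and a temperature $\alpha>0$. For finite $\Lambda\subset\Z^d$, the specification with identity boundary conditions is the law
\[
G_\Lambda(\sigma):=\frac1{Z_\Lambda}\exp\Bigl\{-\alpha\sum_{x\in\Lambda}V(\sigma(x)-x)\Bigr\}
\]
on the permutations that fix every site outside $\Lambda$. The Bose gas leads to the Gaussian potential $V(z)=|z|^2$.

The main theorem of Armend\'ariz, Ferrari, Groisman and Leonardi \cite[Theorem 2.1]{AFGL} concerns strictly convex $V$ and $\alpha>\alpha^*(V)$, where $\alpha^*(V)$ is the subcriticality threshold of a branching process of cycles. It states that $G_\Lambda$ converges to an ergodic Gibbs measure, which is the only Gibbs measure supported on finite-cycle permutations. We ask whether this is true at all temperatures.

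\paragraph{Results} All our potentials are even.

\emph{A criterion.} Theorem \ref{t1} derives all the conclusions of \cite[Theorem 2.1]{AFGL} from an integrability condition on a monomer--dimer model. No parameter has to be small.

\emph{Dimensions one and two.} By Theorem \ref{t2}, the condition holds whenever $e^{-\alpha V}$ has a positive Fourier transform. For the Gaussian potential this is every $\alpha>0$.

\emph{Dimension three and higher.} By Theorem \ref{t3}, at small $\alpha$ two sites in the bulk share a cycle with probability bounded away from zero, and no finite-cycle Gibbs measure exists. This covers $V(z)=|z|^p$ for all $p\ge1$. For $p=2$ it proves the transition observed numerically by Gandolfo, Ruiz and Ueltschi \cite{GRU}.

\emph{Large temperatures.} Theorem \ref{t4} verifies the criterion on a range strictly larger than $\alpha>\alpha^*(V)$, in every dimension $d\ge2$.

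\paragraph{Approach} A permutation is a perfect matching between departures and arrivals. Once unmatched vertices are allowed, the thermodynamic limit exists by Heilmann and Lieb \cite{HL}. We control their removal, uniformly in the volume, by switching alternating paths, a technique used in \cite{HL,vdB}. In two dimensions we combine the Cauchy--Schwarz inequality for permanents \cite{MN} with the complex rotation of McBryan and Spencer \cite{MS}.

For $d\ge3$ we move particles along a random path and compute a second moment. Paths with exponential intersection tails are due to Benjamini, Pemantle and Peres \cite{BPP}, and ours are a variant of those of H\"aggstr\"om and Mossel \cite{HM}. Peres and Sly \cite{PS} moved particles in this way in a lattice with independent perturbations. Such paths give long-range order in \cite{AMMSS,GS}, and to our knowledge a related second moment argument enters the recent work \cite{OAI} on hard spheres. What makes the method work here is that the second moment is essentially the partition function of a system shifted twice, which a switching inequality controls.

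\paragraph{Background and further prospects} Betz \cite{B} proved tightness at all temperatures. Biskup and Richthammer \cite{BR} classified the Gibbs measures for $d=1$, so Theorem \ref{t2} is of interest for $d=2$. There, Taggi and Wu \cite{TW} excluded long-range order and macroscopic cycles in the nearest-neighbour model. We know of no earlier proof of convergence, uniqueness or finiteness of cycles at all temperatures for $d=2$. For nearest-neighbour jumps, Betz and Taggi \cite{BT} showed that cycles stay short beyond the self-avoiding walk threshold, and we use their argument in Section \ref{s5}.

\emph{Long cycles.} These were known for the annealed model \cite{BU}, the double-dimer model \cite{QT} and the interchange process (see \cite{K} and its references). The closest result to Theorem \ref{t3} is that of Klippel, Taggi and Wu \cite{KTW}, for reflection positive weights on tori. Under a Green function condition they prove long-range order, and they obtain macroscopic cycles when the weights are bipartite, which forbids fixed points. Reflection positivity requires $V(e_1)+V(3e_1)\le2V(2e_1)$, so it excludes every finite strictly convex potential. They also show that there is no long-range order when the quantity $\rho$ of Theorem \ref{t4} is less than one.

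\emph{What remains open.} For $d\ge3$ our results leave an intermediate range of temperatures undecided, and we do not prove that there is a single critical point. For $d=2$ we do not reach all temperatures without positivity of the Fourier transform. Potentials that are not even, which \cite{AFGL} allows, are not treated.

\paragraph{Organization of the article} Section \ref{s2} states the theorems and Section \ref{s3} develops the tools. Theorems \ref{t1}--\ref{t3} are proved in Section \ref{s4}. Theorem \ref{t4} and the examples are in Section \ref{s5}.

\section{Notation and Results}\label{s2}

Throughout, $V:\Z^d\to[0,\infty]$ satisfies, for some $c_0>0$,
\begin{equation}\label{hyp}
V(0)=0,\qquad V(-z)=V(z),\qquad V(z)\ge c_0|z|.
\end{equation}
This holds for the restriction to $\Z^d$ of any even strictly convex function on $\R^d$ that vanishes at $0$. Convexity is not otherwise needed. Put $a:=e^{-\alpha V}$ and $\|a\|:=\sum_za(z)$. The weight $w$ of a finite set of jumps is the product of $a(y-x)$ over its jumps $x\to y$.

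Permutations carry the topology of pointwise convergence. The specification $G_{\Lambda|\xi}$ is the law proportional to $\prod_{x\in\Lambda}a(\sigma(x)-x)$ on the permutations that agree with $\xi$ outside $\Lambda$. A measure is \emph{Gibbs} if these are its conditional laws, and \emph{finite-cycle} if almost surely all cycles are finite. We write $\ell_x$ for the length of the cycle of $x$, and $x\lr y$ if $x$ and $y$ share a cycle. Limits $\Lambda\nearrow\Z^d$ are taken along arbitrary finite sets that eventually contain each site. The threshold of \cite{AFGL} is
\[
\alpha^*(V):=\inf\{\alpha:\beta(\alpha)<1\},\qquad\beta(\alpha):=\sum_{\gamma\ni0}|\gamma|\,w(\gamma),
\]
where the sum is over finite cycles of length at least two.

Give each site $x$ two \emph{vertices}, $x^+$ and $x^-$, and identify the jump $x\to y$ with the edge $x^+y^-$. For a finite set $W$ of vertices and $\eps\ge0$, let
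\[
Z_\eps(W):=\sum_{M}w(M)\,\eps^{|W|-2|M|},
\]
summed over the matchings $M$ in $W$. Unmatched vertices are called \emph{monomers}. Write $Z:=Z_0$ and $\bL:=\{x^+,x^-:x\in\Lambda\}$, so that $Z(\bL)=Z_\Lambda$. For $\eps>0$ define
\[
m_W(v):=\frac{Z_\eps(W\setminus v)}{Z_\eps(W)},\qquad
\mm(\eps):=\sup_\Lambda\max_{v\in\bL}m_{\bL}(v),\qquad
\cI(\eps):=\int_0^\eps\mm(t)^2\,\frac{dt}t .
\]
Since $\mm(\eps)\le1/\eps$, finiteness of $\cI$ is a condition at $0$ only.

\begin{theorem}\label{t1}
A criterion.

\noindent Suppose that $\cI(1)<\infty$. Then there are random permutations $\zeta_\Lambda$, $\Lambda$ finite, and $\zeta_{\Z^d}$ on one probability space, with the following properties. Here $\mu$ is the law of $\zeta_{\Z^d}$.

\noindent (i) Each $\zeta_\Lambda$ has law $G_\Lambda$.

\noindent (ii) Almost surely $\zeta_\Lambda(x)\to\zeta_{\Z^d}(x)$ for all $x$ as $\Lambda\nearrow\Z^d$. In particular $G_\Lambda\to\mu$ weakly.

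\noindent (iii) $\mu$ is a translation invariant, mixing Gibbs measure with mean jump $0$.

\noindent (iv) $\mu$ is finite-cycle, and it is the only finite-cycle Gibbs measure.

\noindent Moreover, for $n\ge4$,
\begin{equation}\label{tail}
\mu(\ell_0\ge n)\le8\|a\|\;\cI\bigl(8\|a\|/n\bigr)^{1/2}.
\end{equation}
\end{theorem}

\begin{theorem}\label{t2}
Dimensions one and two.

\noindent Let $d\le2$, and suppose that $\hat a(k):=\sum_za(z)e^{ik\cdot z}>0$ for all $k\in\R^d$. Then (i)--(iv) of Theorem \ref{t1} hold, and $\mu(\ell_0\ge n)\le Cn^{-c}$ for some $C,c>0$.
\end{theorem}

For the next theorem we assume that $V$ is finite and that, for some $K<\infty$ and $\delta\in(0,1)$,
\begin{equation}\label{reg}
|V(z')-V(z)|\le K(1+V(z))^{1-\delta}\qquad\text{whenever }|z'-z|=1.
\end{equation}

\begin{theorem}\label{t3}
Dimension three and higher.

\noindent Let $d\ge3$ and assume \eqref{reg}. For every sufficiently small $\alpha>0$ there is $c>0$ such that:

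\noindent (i) $G_\Lambda(x\lr y)\ge c$ whenever $n:=\|y-x\|_\infty\ge1$ and $\Lambda$ contains all sites of $x+[-16n,16n]^d$.

\noindent (ii) Along cubes $\Lambda$ centred at $0$, $\liminf G_\Lambda(\ell_0)/|\Lambda|>0$. Every limit point $\nu$ of $G_\Lambda$, as $\Lambda\nearrow\Z^d$, has $\nu(\ell_x=\infty)\ge c$ for all $x$.

\noindent (iii) Under every Gibbs measure there is almost surely an infinite cycle.
\end{theorem}

Finally, summing over self-avoiding walks $\omega$ from $0$ with arbitrary steps $z$, let
\[
\tilde\chi(\alpha):=\sum_\omega\prod_{\text{steps }z\text{ of }\omega}\frac{a(z)}{\sqrt{1+a(z)^2}},\qquad
\alpha_1(V):=\inf\{\alpha:\tilde\chi(\alpha)<\infty\}.
\]

\begin{theorem}\label{t4}
Large temperatures.

\noindent Statements (i)--(iv) of Theorem \ref{t1} hold if $\alpha>\alpha_1(V)$, and in particular if $\rho:=\|a\|-1<1$. If $d\ge2$ and $V$ is finite at the unit vectors, then $\alpha_1(V)<\alpha^*(V)$.
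\end{theorem}

Let $\tau_v(x):=x+v$, and let $\mu\tau_v$ be the law of $\tau_v\circ\sigma$ when $\sigma$ has law $\mu$.

\begin{corollary}\label{c5}
The Gaussian case.

\noindent Let $V(z)=|z|^2$. Statements (i)--(iv) of Theorem \ref{t1} hold for every $\alpha>0$ if and only if $d\le2$. Whenever they hold, $G_{\Lambda|\tau_v}$ converges, for each $v\in\Z^d$, to the ergodic Gibbs measure $\mu\tau_v$.
\end{corollary}

\subsection{Sketch of the proofs}

\emph{Finite cycles.} Changing $\log\eps$ changes the probability of a local event at a rate of order at most $\mm(\eps)^2$, in any volume. Hence the limits $\eps\to0$ and $\Lambda\nearrow\Z^d$ commute if $\cI(1)<\infty$. A long cycle can be cut into arcs and every second arc reversed. This creates monomers, and shows that a positive density of long cycles would make the free energy grow linearly in $\eps$.

\emph{Infinite cycles.} We compare permutations with configurations containing two open paths, from near $x$ to near $y$. Shifting the departure points along a lattice path turns the second kind into the first. The Cauchy--Schwarz inequality then leads to a system shifted along two independent paths. The cost is a factor close to one for each intersection, and for $d\ge3$ the number of intersections has an exponential moment.

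\section{Matchings and random paths}\label{s3}

\paragraph{Switching}
The symmetric difference of two matchings is a disjoint union of alternating paths and cycles. To \emph{switch} a component is to exchange its edges between the two matchings. This preserves the symmetric difference, the total number of edges and the product of the weights.

Given finite vertex sets $W_1,W_2$, call a vertex of $W_1\triangle W_2$ \emph{red} if it is a $+$ vertex of $W_1$ or a $-$ vertex of $W_2$. Otherwise call it \emph{blue}.

\begin{lemma}\label{switch}
Suppose that $W_1\triangle W_2$ is partitioned into pairs, each of one colour. Then
\[
Z(W_1)Z(W_2)\le\sum_TZ(W_1\triangle T)\,Z(W_2\triangle T),
\]
where $T$ ranges over the sets consisting of exactly one vertex from each pair.
\end{lemma}

\begin{proof}
Let $M_i$ be a perfect matching of $W_i$. The endpoints of the paths of $M_1\triangle M_2$ are exactly the vertices of $W_1\triangle W_2$. A path with both ends in the same $W_i$ has odd length, so its ends have opposite signs. Any other path has even length, and its ends have the same sign. In both cases the ends have different colours.

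Contract each pair to a point. The paths then form a bipartite multigraph in which all degrees are two, and such a graph has a perfect matching. Choose one, switch the corresponding paths, and let $T$ be the set of their endpoints. The result is a pair of perfect matchings of $W_1\triangle T$ and $W_2\triangle T$. Given $T$, we recover $(M_1,M_2)$ by switching the paths that end in $T$.
\end{proof}

\begin{corollary}\label{apriori}
For $X\subset\bL$ and $u\in\Lambda$,
\begin{equation}\label{ap}
Z(\bL\setminus X)\le2^{|X|/2}Z_\Lambda,\qquad Z_{\Lambda\setminus u}\ge\frac{Z_\Lambda}{4\|a\|^2}.
\end{equation}
In particular $G_\Lambda(\sigma(x)=y)\le2a(y-x)$.
\end{corollary}

\begin{proof}
Write $X=U^+\cup\tilde U^-$ with $U,\tilde U\subset\Lambda$. We may assume $|U|=|\tilde U|$, since otherwise $Z(\bL\setminus X)=0$. As $a(0)=1$, $Z_\Lambda$ increases with $\Lambda$. So we may delete $U\cap\tilde U$ from $\Lambda$ and assume that $U$ and $\tilde U$ are disjoint.

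Take $W_1=\bL\setminus X$ and $W_2=\bL\setminus(U^-\cup\tilde U^+)$, with the pairs $\{u^+,u^-\}$ for $u\in U\cup\tilde U$. Each pair has one colour, and $Z(W_1)=Z(W_2)$ because $a$ is even. Lemma \ref{switch} gives
\[
Z(\bL\setminus X)^2\le\sum_{R\sqcup R'=U\cup\tilde U}Z_{\Lambda\setminus R}\,Z_{\Lambda\setminus R'}\le2^{|X|}Z_\Lambda^2 .
\]
When $X=\{u^+,y^-\}$ with $y\ne u$, the middle sum is at most $4Z_{\Lambda\setminus u}Z_\Lambda$. This bound on $Z(\bL\setminus X)^2$ is also true for $y=u$. Hence
\[
Z_\Lambda=\sum_{y\in\Lambda}a(y-u)Z(\bL\setminus\{u^+,y^-\})\le2\|a\|\,(Z_{\Lambda\setminus u}Z_\Lambda)^{1/2}.\qedhere
\]
\end{proof}

\paragraph{Adding monomers}
Let $P_{\Lambda,\eps}$ be the law on matchings of $\bL$ with partition function $Z_\eps(\bL)$, so that $P_{\Lambda,0}=G_\Lambda$. For a finite matching $F$, write $P_{\Lambda,\eps}(F)$ for the probability that all edges of $F$ are present. The next lemma is essentially in \cite{HL}.

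\begin{lemma}\label{hl}
For $\eps>0$, $P_{\Lambda,\eps}(F)$ converges as $\Lambda\nearrow\Z^d$.
\end{lemma}

\begin{proof}
This probability is $w(F)$ times a telescoping product of $2|F|$ ratios $m_W(v)$. So it suffices to show that $m_{W_n}(v)$ converges whenever the indicator functions of the $W_n$ converge pointwise. Set $m_W(u)=0$ for $u\notin W$. Expanding at $v\in W$ gives
\[
m_W(v)=\Bigl(\eps+\sum_uw(uv)\,m_{W\setminus v}(u)\Bigr)^{-1},
\]
where $u$ ranges over the vertices of sign opposite to $v$. By induction, $m_W(v)$ is analytic in $\operatorname{Re}\eps>0$, has positive real part, and has modulus at most $1/\operatorname{Re}\eps$.

For real $\eps$, let $s$ be the supremum of $\limsup_n|m_{W_n}(v)-m_{W'_n}(v)|$ over all $v$ and all pairs of sequences with a common limit. The recursion and Fatou's lemma give $s\le\eps^{-2}\|a\|s$. Thus $s=0$ for $\eps^2>\|a\|$, which proves convergence for these $\eps$. Vitali's theorem extends it to all $\eps>0$.
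\end{proof}

\begin{lemma}\label{deriv}
For all $\Lambda$ and $F$, $\;|P_{\Lambda,\eps}(F)-G_\Lambda(F)|\le2|F|\,\cI(\eps)$.
\end{lemma}

\begin{proof}
Let $M,M'$ be independent with law $P_{\Lambda,\eps}$. Differentiation gives
\[
\eps\,\partial_\eps P_{\Lambda,\eps}(F)=\E\bigl[(\mathbf 1_{F\subset M}-\mathbf 1_{F\subset M'})(|M'|-|M|)\bigr].
\]
Given $M\cap M'$ and $M\triangle M'$, the two states of each component are equally likely, independently over components. Each path contributes $0$ or $\pm1$ to $|M'|-|M|$, and each cycle contributes $0$. The contribution of a component with no edge in $F$ averages to zero. Therefore
\begin{equation}\label{cov}
|\eps\,\partial_\eps P_{\Lambda,\eps}(F)|\le2\sum_{e\in F}P\bigl(e\in M,\ e\text{ lies on a path of }M\triangle M'\bigr).
\end{equation}

On this event, with $e=x^+y^-$, delete $e$ from $M$. The component of $y^-$ is now a path, possibly without edges, that avoids $x^+$. Switching it produces a matching in $\bL\setminus x^+$ and a matching in $\bL\setminus y^-$, with the same total number of monomers as $(M,M')$. The map is injective. So the probability in \eqref{cov} is at most $w(e)\,m_{\bL}(x^+)\,m_{\bL}(y^-)\le\mm(\eps)^2$. Now integrate in $\eps$.
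\end{proof}

\begin{lemma}\label{long}
For $0<h\le1$ and $\eps=2\|a\|h$,
\[
\frac1{|\Lambda|}\sum_{x\in\Lambda}G_\Lambda(\ell_x\ge4/h)\le\frac4h\int_0^\eps\mm(t)\,dt .
\]
\end{lemma}

\begin{proof}
Consider pairs $(\sigma,F)$, where $\sigma$ permutes $\Lambda$ and $F$ is a set of its jumps containing an even number from each cycle. Then
\[
\Sigma:=\sum_{\sigma,F}w(\sigma)h^{|F|}=Z_\Lambda\,G_\Lambda\Bigl(\prod_{\gamma\in\sigma}\frac{(1+h)^{|\gamma|}+(1-h)^{|\gamma|}}2\Bigr).
\]
Deleting $F$ cuts some cycles into an even number of arcs, which may be single sites. Reverse every second arc, keeping the direction of the arc that contains the lexicographically first site of the cycle. A deleted jump $x\to y$ leaves the pair $\{x^+,y^+\}$ unmatched if the arc of $x$ is kept, and the pair $\{x^-,y^-\}$ otherwise.

We obtain a family $\mathcal P$ of disjoint pairs of vertices of equal sign, with union $X$, and a perfect matching of $\bL\setminus X$. Together they determine $(\sigma,F)$. Hence
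\[
\Sigma\le\sum_{\mathcal P}Z(\bL\setminus X)\prod_{\{x^\pm,y^\pm\}\in\mathcal P}h\,a(y-x).
\]
Apply Lemma \ref{switch} to $\bL\setminus X$ and $\bL$, and bound the first factor on its right side by \eqref{ap}. This gives $Z(\bL\setminus X)\le\sum_T2^{|T|}Z(\bL\setminus T)$, where $T$ takes one vertex from each pair. Summing over the partners of the vertices of $T$,
\[
\Sigma\le\sum_{T\subset\bL}(2\|a\|h)^{|T|}Z(\bL\setminus T)=Z_\eps(\bL)\le Z_\Lambda\exp\Bigl\{2|\Lambda|\int_0^\eps\mm(t)\,dt\Bigr\}.
\]
The last step uses $\partial_\eps\log Z_\eps(\bL)=\sum_vm_{\bL}(v)$.

Each factor in the product over $\gamma$ is at least $1$. If $|\gamma|\ge4/h$, its logarithm is at least $(h|\gamma|-1)\log2\ge h|\gamma|/2$. Jensen's inequality completes the proof.
\end{proof}

\paragraph{Finite-cycle measures}
The following is a form of the spatial Markov property of \cite{BT}.

\begin{lemma}\label{markov}
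Let $\nu$ be a finite-cycle Gibbs measure. For a cube $Q$, let $\Lambda_Q$ be the set of sites whose cycles lie in $Q$. Given $\Lambda_Q=\Lambda$, the restriction of $\sigma$ to $\Lambda$ has law $G_\Lambda$. Almost surely $\Lambda_Q\nearrow\Z^d$ as $Q\nearrow\Z^d$.
\end{lemma}

\begin{proof}
For $\Lambda\subset Q$, the event $\{\Lambda_Q=\Lambda\}$ says that $\sigma(\Lambda^c)=\Lambda^c$ and that no cycle in $\Lambda^c$ lies in $Q$. It is determined by $\sigma$ outside $\Lambda$, and on it the specification in $\Lambda$ is $G_\Lambda$. The last claim holds because all cycles are finite.
\end{proof}

\paragraph{Random paths}

\begin{lemma}\label{paths}
Let $d\ge3$ and $y_1-x_1=n=\|y-x\|_\infty\ge1$. There is a random sequence of sites $\pi=(\pi_{-1},\dots,\pi_{n+1})$ such that
\[
\pi_{-1}=x-e_1,\quad\pi_0=x,\quad\pi_n=y,\quad\pi_{n+1}=y+e_1,
\]
the first coordinate of $\pi_t$ is $x_1+t$, and $\|\pi_{t+1}-\pi_t\|_\infty\le15$. For an independent copy $\pi'$,
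\[
\E\bigl[1.01^{\,|\pi\cap\pi'|}\bigr]\le2 .
\]
\end{lemma}

\begin{proof}
Let $\xi_{j,k}$ be independent and uniform on $\{se_2+s'e_3:s,s'\in[-1,1]\}$. For $0\le t\le n$ put
\[
\Xi_t:=\sum_{j\ge0}\ \sum_{1\le k\le2^{-j}n-1}2^{3j/4}\,\xi_{j,k}\,\bigl(1-|2^{-j}t-k|\bigr)_+,\qquad
\pi_t:=\Bigl\lfloor x+\frac tn(y-x)+\Xi_t\Bigr\rfloor,
\]
rounding each coordinate. Then $\Xi_0=\Xi_n=0$, and each coordinate of $\Xi$ has Lipschitz constant at most $2\sum_j2^{-j/4}<13$. This gives the deterministic properties.

Fix $0=t_0<t_1<\dots<t_m<n$ and put $r_i:=\min(t_i-t_{i-1},n-t_i)$. If $r_i\ge2$, choose $j$ with $2^{j+1}\le r_i<2^{j+2}$, and let $k$ be an integer nearest to $2^{-j}t_i$. The tent function with indices $(j,k)$ is supported in $[t_{i-1},n]$, so it occurs in the sum. It vanishes at $t_1,\dots,t_{i-1}$ and is at least $1/2$ at $t_i$. Given all variables other than $\xi_{j,k}$, the site $\pi_{t_i}$ therefore takes any given value with probability at most $2^{-3j/2}\le8r_i^{-3/2}$. The last bound is trivial for $r_i=1$.

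It follows that $P(\pi_{t_i}=\pi'_{t_i}\text{ for all }i)\le\prod_i8r_i^{-3/2}$. Let $N:=\#\{0<t<n:\pi_t=\pi'_t\}$. Summing over $t_m,\dots,t_1$ in turn gives
\[
\E\binom Nm\le\Bigl(16\sum_{r\ge1}r^{-3/2}\Bigr)^m\le42^m .
\]
Since $|\pi\cap\pi'|=N+4$, the expectation in the lemma is at most $1.01^4/(1-0.42)<2$.
\end{proof}

\section{Proofs of the main theorems}\label{s4}

\paragraph{The criterion. Proof of Theorem \ref{t1}.}
Lemmas \ref{hl} and \ref{deriv} show that $G_\Lambda(F)$ converges for every finite matching $F$. By Corollary \ref{apriori}, the laws of $\sigma(x)$ and $\sigma^{-1}(x)$ are tight. So $G_\Lambda$ converges weakly to a probability measure $\mu$ on permutations.

(i), (ii) Enumerate $\Z^d$ as $x_1,x_2,\dots$ and take independent uniform variables $U_k$ on $[0,1]$. Under each $G_\Lambda$ and under $\mu$, sample the image of $x_k$ given the earlier images by applying the quantile transform, for this enumeration, to $U_k$. Almost surely no $U_k$ is an endpoint of an interval used for $\mu$. The conditional probabilities converge, so by induction on $k$ we have $\zeta_\Lambda(x_k)=\zeta_{\Z^d}(x_k)$ for all large $\Lambda$.

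(iii) The limit does not depend on the exhaustion, so $\mu$ is invariant under translations and under $x\mapsto-x$. Its jumps are integrable by Corollary \ref{apriori}, hence centred. If $f$ is bounded and local, so is $\xi\mapsto G_{\Lambda'|\xi}f$ for each finite $\Lambda'$, because the law inside $\Lambda'$ depends on $\xi$ only through the set $\xi(\Lambda')$. The Gibbs property therefore passes to the limit. Mixing is proved below.

(iv) The event $\{\ell_0\ge n\}$ is open and closed. Thus $G_\Lambda(\ell_x\ge n)$ is close to $\mu(\ell_0\ge n)$ whenever $x$ is far from $\Lambda^c$. Apply Lemma \ref{long} to large cubes, with $h=4/n$ and $\eps=8\|a\|/n$. With the Cauchy--Schwarz inequality we get
\[
\mu(\ell_0\ge n)\le\frac{8\|a\|}\eps\int_0^\eps\mm(t)\,dt\le8\|a\|\,\cI(\eps)^{1/2}.
\]
This is \eqref{tail}, and it shows that $\mu$ is finite-cycle. If $\nu$ is any finite-cycle Gibbs measure, Lemma \ref{markov} and bounded convergence give $\nu(F)=\lim_Q\int G_{\Lambda_Q}(F)\,d\nu=\mu(F)$.

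Finally, conditioning $\mu$ on a tail event of positive probability gives a finite-cycle Gibbs measure, which must be $\mu$. So $\mu$ is tail trivial, and hence mixing. \qed

\paragraph{Dimensions one and two. Proof of Theorem \ref{t2}.}
We show that $\mm(\eps)\le C\eps^c$ for $\eps\le1/8$. Theorem \ref{t1} then gives all the claims. By symmetry it is enough to bound $m_{\bL}(0^+)$, uniformly in $\Lambda\ni0$. The matrix $A:=(a(y-x))_{x,y\in\Lambda}$ satisfies $A\ge\lambda:=\min\hat a>0$ as a quadratic form.

\emph{A Cauchy--Schwarz inequality.} Let $Z_{B,h}(W)$ be the partition function with weight $B_{xy}$ for the edge $x^+y^-$ and weight $h_x\ge0$ for a monomer at $x^\pm$. Suppose that $B$ and $A'$ have nonnegative entries, that $A'_{xx}\ge1$ for all $x$, and that
\begin{equation}\label{block}
\begin{pmatrix}A'&B\\B^T&A'\end{pmatrix}\quad\text{is positive semidefinite.}
\end{equation}
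Let $(\phi,\psi)$ be a circularly symmetric complex Gaussian vector with this covariance. For $u\in\Lambda$, Wick's formula gives
\begin{align}
Z_{B,h}(\bL\setminus u^+)&=\E\Bigl[\prod_{x\ne u}(\phi_x+h_x)\prod_y(\bar\psi_y+h_y)\Bigr]\notag\\
&\le Z_{A',h}\bigl(\overline{\Lambda\setminus u}\bigr)^{1/2}Z_{A',h}(\bL)^{1/2}\le Z_{A',h}(\bL).\label{cs}
\end{align}
The case $B=A'=A$ shows that
\begin{equation}\label{field}
\partial_{h_u}\log Z_{A,h}(\bL)\le2 .
\end{equation}

\emph{The tilt.} Let $L:=\eps^{-1/3}\ge2$ and $0<\eta\le1$, and put
\[
\theta_x:=\eta\Bigl(\log\frac L{1+|x|}\Bigr)_+,\qquad B_{xy}:=a(y-x)e^{\theta_y-\theta_x},\qquad h_x:=\eps e^{\theta_x}.
\]
Attach a factor $e^{\mp\theta_x}$ to each vertex $x^\pm$ of $\bL\setminus0^+$. The product of these factors is $L^\eta$, so
\begin{equation}\label{tilt}
L^\eta Z_\eps(\bL\setminus0^+)\le Z_{B,h}(\bL\setminus0^+).
\end{equation}

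Let $s_x:=\sum_ya(y-x)\sinh^2(\theta_y-\theta_x)$, and let $D$ be the diagonal matrix with entries $D_x:=(1+\|a\|/\lambda)s_x$. We claim that \eqref{block} holds with $A'=A+D$. Write $B=A+B_1+B_2$, where $B_1$ and $B_2$ have entries $a(y-x)\sinh(\theta_y-\theta_x)$ and $a(y-x)(\cosh(\theta_y-\theta_x)-1)$. Since $B_1$ is antisymmetric, the form \eqref{block} at a real vector $(f,-g)$ equals
\[
\langle f-g,A(f-g)\rangle-2\langle f-g,B_1g\rangle-2\langle f,B_2g\rangle+\langle f,Df\rangle+\langle g,Dg\rangle .
\]
The first two terms add up to at least $-\lambda^{-1}|B_1g|^2\ge-\lambda^{-1}\|a\|\sum_xs_xg_x^2$. Because $\cosh t-1\le\sinh^2t$, the third is at least $-\sum_xs_x(f_x^2+g_x^2)$. This proves the claim.

\emph{The cost of the tilt.} Let $|x|\le|y|$ and $t:=|y-x|/(1+|x|)$. Then $0\le\theta_x-\theta_y\le\eta\log(1+t)$, and the difference vanishes unless $|x|<L$. Also $\sinh(\eta\log(1+t))\le\eta t$. As $d\le2$,
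\[
\sum_xD_x\le2\Bigl(1+\frac{\|a\|}\lambda\Bigr)\eta^2\sum_za(z)|z|^2\sum_{|x|<L}\frac1{(1+|x|)^2}\le C_1\eta^2\log L,
\]
where $C_1\ge1$ depends only on $a$. Moreover $\sum_x(h_x-\eps)\le\eps L(2L+1)^2\le9$. Comparing terms and then using \eqref{field},
\[
Z_{A+D,h}(\bL)\le e^{\sum_xD_x}Z_{A,h}(\bL)\le e^{18}L^{C_1\eta^2}Z_\eps(\bL).
\]
Combine this with \eqref{tilt} and \eqref{cs}, and take $\eta=1/(2C_1)$. We obtain $m_{\bL}(0^+)\le e^{18}\eps^{\eta/6}$. \qed

\paragraph{Dimension three and higher. Proof of Theorem \ref{t3}.}
We first choose $\alpha$. Let
\[
\Delta(z):=\max_{\|z'-z\|_\infty\le90}|V(z')-V(z)|.
\]
Iterating \eqref{reg} gives $\Delta\le K'(1+V)^{1-\delta}$ for some $K'$. Put
\[
\kappa:=\max\{e^{3\alpha\Delta(z)}:V(z)\le\alpha^{-1-\delta}\},\qquad b:=a\,e^{3\alpha\Delta}\,\mathbf 1\{V>\alpha^{-1-\delta}\},
\]
so that $ae^{3\alpha\Delta}\le\kappa(a+b)$. As $\alpha\to0$ we have $\log\kappa=O(\alpha^{\delta^2})$. For small $\alpha$, $3\Delta\le V/2$ on the support of $b$, and so
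\[
\|b\|:=\sum_zb(z)\le e^{-\alpha^{-\delta}/4}\sum_ze^{-\alpha c_0|z|/4}\longrightarrow0 .
\]
Fix $\alpha$ so small that
\begin{equation}\label{small}
\kappa^2(1+2\|b\|)^2\le1.01 .
\end{equation}

(i) After relabelling and orienting the axes, we may assume that $y_1-x_1=n$. The paths of Lemma \ref{paths} then lie in $\Lambda$. Put
\[
x':=x-e_1,\quad y':=y+e_1,\quad\Lambda_x:=\Lambda\setminus\{x,x'\},\quad\Lambda_y:=\Lambda\setminus\{y,y'\}.
\]
Let $\Omega$ be the set of bijections $\sigma:\Lambda_y\to\Lambda_x$, and let $\mathcal Z:=\sum_{\sigma\in\Omega}w(\sigma)$.

\emph{From open paths to a cycle.} An element of $\Omega$ consists of cycles and of two disjoint directed paths from $\{x,x'\}$ to $\{y,y'\}$. Reverse the path that starts at $x'$. Add the jump $x'\to x$ and a jump from the end of the path of $x$ to the other site of $\{y,y'\}$. The result is a permutation of $\Lambda$ with $x\lr y$, and the map is injective. Hence
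\begin{equation}\label{close}
G_\Lambda(x\lr y)\ge a(e_1)^2\,\mathcal Z/Z_\Lambda .
\end{equation}

\emph{The shift.} Define a bijection $T_\pi:\Lambda_y\to\Lambda_x$ by $T_\pi\pi_t=\pi_{t+2}$ for $-1\le t\le n-1$, and $T_\pi u=u$ for $u\notin\pi$. For $\sigma\in\Omega$ put
\[
w_\pi(\sigma):=\prod_{u\in\Lambda_y}a(\sigma(u)-T_\pi u).
\]
This is the weight of the permutation $\sigma\circ T_\pi^{-1}$ of $\Lambda_x$. So $\sum_\sigma w_\pi(\sigma)=Z_{\Lambda_x}$ for every $\pi$. Average over $\pi$ and apply the Cauchy--Schwarz inequality on $\Omega$:
\begin{equation}\label{second}
Z_{\Lambda_x}^2\le\mathcal Z\sum_{\sigma\in\Omega}\frac{(\E\,w_\pi(\sigma))^2}{w(\sigma)}=\mathcal Z\;\E\,\Phi(\pi,\pi'),\qquad
\Phi(\pi,\pi'):=\sum_{\sigma\in\Omega}\frac{w_\pi(\sigma)w_{\pi'}(\sigma)}{w(\sigma)}.
\end{equation}

\emph{The double shift.} Fix $\pi,\pi'$ and let
\[
J:=\{u\in\pi\cap\Lambda_y:u\in\pi'\text{ or }T_\pi u\in\pi'\},\qquad J_0:=\{\pi_{n-2},\pi_{n-1}\}\subset J .
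\]
Then $|J|\le2|\pi\cap\pi'|$. Define $Yu:=T_{\pi'}T_\pi u$ on $\Lambda_y\setminus J_0$, where it is an injective map into $\Lambda$, and $Yu:=u$ on $J_0$. The factor of a site $u$ in the summand of $\Phi$ is
\begin{equation}\label{factor}
\frac{a(\sigma(u)-T_\pi u)\,a(\sigma(u)-T_{\pi'}u)}{a(\sigma(u)-u)}.
\end{equation}
If $u\notin J$, one of $T_\pi u$, $T_{\pi'}u$ equals $u$ and the other equals $Yu$. Then \eqref{factor} is exactly $a(\sigma(u)-Yu)$. If $u\in J$, the three sites $u$, $T_\pi u$, $T_{\pi'}u$ are within sup-distance $90$ of $Yu$. Then \eqref{factor} is at most $\kappa\,(a+b)(\sigma(u)-Yu)$.

Expand the product of the terms $a+b$ over $J\setminus J_0$, and let $J'$ be the set of sites at which $b$ is chosen. Fix the values of $\sigma$ on $J'\cup J_0$. Since $Y$ is injective on the other sites, the remaining sum has the form $Z(\bL\setminus X)$ with $|X|=2(|J'|+4)$. By \eqref{ap} it is at most $2^{|J'|+4}Z_\Lambda$. Summing over the fixed values and over $J'$, and using \eqref{small} and $\|b\|\le\|a\|$, we get
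\[
\Phi(\pi,\pi')\le16\,Z_\Lambda\,(\|a\|+\|b\|)^2\bigl[\kappa(1+2\|b\|)\bigr]^{|J|}\le64\,\|a\|^2Z_\Lambda\;1.01^{\,|\pi\cap\pi'|}.
\]

Lemma \ref{paths} now gives $\E\,\Phi\le2^7\|a\|^2Z_\Lambda$. The second bound in \eqref{ap}, used twice, gives $Z_{\Lambda_x}\ge2^{-4}\|a\|^{-4}Z_\Lambda$. By \eqref{second} and \eqref{close}, (i) holds with
\[
c:=2^{-15}\,\|a\|^{-10}\min_ia(e_i)^2 .
\]

(ii) Summing (i) over $y$ gives the first claim. For a cube $Q$ centred at $x$, an integer $k$, and all large $\Lambda$,
\[
c|Q|\le\sum_{y\in Q}G_\Lambda(x\lr y)\le k+|Q|\,G_\Lambda(\ell_x\ge k).
\]
Pass to the limit point $\nu$, then let $Q\nearrow\Z^d$, and then let $k\to\infty$.

(iii) The event that all cycles are finite is unchanged by modifications at finitely many sites. If it had positive probability under a Gibbs measure, conditioning on it would give a finite-cycle Gibbs measure $\nu$. By Lemma \ref{markov} and (i), $\nu(0\lr y)\ge c$ for every $y$. But the cycle of $0$ is finite, so $\nu(0\lr y)\to0$ as $|y|\to\infty$. This is a contradiction. \qed

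\section{Bounds on $\alpha_1(V)$}\label{s5}

\subsection{A general bound}

Let $\chi(\alpha):=\sum_\omega w(\omega)$, summed over self-avoiding walks from $0$. The first lemma adapts \cite[Section 3]{BT}.

\begin{lemma}\label{saw}
For all $\eps>0$, $\;\mm(\eps)\le\eps\tilde\chi(\alpha)$.
\end{lemma}

\begin{proof}
In a matching of $\bL\setminus x^-$, follow the jumps starting from $x$. They form a self-avoiding walk $\omega$ that ends at a monomer, so
\[
Z_\eps(\bL\setminus x^-)=\eps\sum_\omega w(\omega)\,Z_\eps\bigl(\overline{\Lambda\setminus\omega}\bigr).
\]
We have $Z_\eps(\bL)\ge Z_\eps(\overline{\Lambda\setminus\omega})\,Z_\omega$, where $Z_\omega$ counts permutations of the sites of $\omega$. Using transpositions along the odd steps only, or along the even steps only, and taking the geometric mean, gives $Z_\omega\ge\prod_z(1+a(z)^2)^{1/2}$. The vertex $x^+$ is symmetric.
\end{proof}

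The second lemma adapts classical arguments of Hammersley and Welsh \cite[Sections 3.1--3.2]{MaS} to weighted steps.

\begin{lemma}\label{ham}
Let $d\ge2$ and let $V$ be finite at the unit vectors. If $\beta(\alpha')<\infty$ and $\alpha>\alpha'$, then $\chi(\alpha)<\infty$.
\end{lemma}

\begin{proof}
A \emph{bridge} to $z$ is a self-avoiding walk from $0$ to $z$ whose sites after the first have first coordinate in $(0,z_1]$. Let $\mathrm{Br}_\alpha(z)$ be the total weight of these bridges. Choose $v\ne0$ orthogonal to $z$, and a unit lattice vector $e$ with $v\cdot e>0$.

The periodic continuation of a bridge is self-avoiding. One period of it, started at a maximum of $u\mapsto v\cdot u$ and translated, is a walk from $0$ to $z$ in $\{v\cdot u\le0\}$. Similarly, a second bridge gives a walk from $e$ to $z+e$ in $\{v\cdot u\ge v\cdot e\}$. Reverse the second walk and join the two with steps $\pm e$. This makes a cycle $\gamma\ni0$, and each cycle arises from at most $|\gamma|^2$ pairs of bridges. So at a temperature $\alpha''\in(\alpha',\alpha)$,
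\[
a(e)^2\,\mathrm{Br}_{\alpha''}(z)^2\le\sum_{\gamma\ni0}|\gamma|^2w(\gamma)\le C\beta(\alpha'),
\]
because every step has energy at least $c_0$. A walk to $z$ has energy at least $c_0|z|$, and therefore $\mathrm{Br}:=\sum_z\mathrm{Br}_\alpha(z)<\infty$.

Consider a walk from $0$ whose later sites all have positive first coordinate. Cut it at its last maximum, then at the last minimum of the remainder, and so on. Up to the symmetry $u\mapsto-u$, the pieces are bridges of strictly decreasing widths. Such walks therefore have total weight at most $\prod_{k\ge1}\bigl(1+\sum_{z_1=k}\mathrm{Br}_\alpha(z)\bigr)\le e^{\mathrm{Br}}$. An arbitrary walk, cut at its last minimum, gives two such walks once the first part is reversed and preceded by a step $e_1$. Hence $\chi(\alpha)\le a(e_1)^{-1}e^{2\mathrm{Br}}$.
\end{proof}

\paragraph{Large temperatures. Proof of Theorem \ref{t4}.}
The function $\tilde\chi$ is nonincreasing, and $\tilde\chi\le\chi\le\sum_n\rho^n$. So the first claim follows from Lemma \ref{saw} and Theorem \ref{t1}.

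For the second, let $\alpha_0:=\inf\{\alpha:\chi(\alpha)<\infty\}$. It is finite, and it is at most $\alpha^*(V)$ by Lemma \ref{ham}. It is positive, because all walks with steps $e_1$ and $e_2$ are self-avoiding. We show that $\tilde\chi(\alpha_0-\eta)<\infty$ for small $\eta\in(0,\alpha_0/2)$.

Choose $R$ with $e^{-\alpha_0R/4}\sum_ze^{-\alpha_0V(z)/4}\le1/2$. The $n$-step walks with energy $H>Rn$ then contribute at most $2^{-n}$. If $H\le Rn$, at least half of the steps have $V\le2R$, and the walk contributes at most
\[
e^{-(\alpha_0+\eta)H}\,e^{2\eta Rn}\,\bigl(1+e^{-4\alpha_0R}\bigr)^{-n/4}\le e^{-(\alpha_0+\eta)H}
\]
once $\eta$ is small. These terms sum to at most $\chi(\alpha_0+\eta)<\infty$. \qed

\subsection{Examples}

\paragraph{The Gaussian potential. Proof of Corollary \ref{c5}.}
Poisson summation gives $\hat a>0$ for every $\alpha$, and \eqref{reg} holds with $\delta=1/2$. The first claim follows from Theorems \ref{t2} and \ref{t3}. For a permutation $\sigma$ of $\Lambda$,
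\[
\sum_{x\in\Lambda}|\sigma(x)+v-x|^2=\sum_{x\in\Lambda}|\sigma(x)-x|^2+|\Lambda|\,|v|^2 .
\]
Thus $G_{\Lambda|\tau_v}=G_\Lambda\tau_v$, as observed in \cite{AFGL}, and these measures converge to $\mu\tau_v$. The limit is Gibbs by the argument for Theorem \ref{t1}(iii). It is ergodic because $\sigma\mapsto\tau_v\circ\sigma$ commutes with translations. \qed

\medskip
Here $\rho<1$ reads $\bigl(\sum_{k\in\Z}e^{-\alpha k^2}\bigr)^d<2$. For $d=3$ this gives (i)--(iv) for all $\alpha\ge2.05$. The condition $\rho<0.445$ of \cite{AFGL} requires $\alpha$ above about $2.73$, and the simulations of \cite{GRU} place the transition near $1.7$.

\paragraph{Power potentials}
The potential $V(z)=|z|^p$ satisfies \eqref{hyp} and \eqref{reg} for every $p\ge1$, so Theorem \ref{t3} applies when $d\ge3$. For $1\le p\le2$, Bernstein's theorem shows that $e^{-\alpha V}$ is a mixture of Gaussians. Hence $\hat a>0$, and Theorem \ref{t2} applies at every temperature when $d\le2$.

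\end{document}
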